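\documentclass[10pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Hyp}{\mathsf{H}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\begin{document}

\title{Mean-Field Avalanches in Activated Random Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study driven-dissipative Activated Random Walks on $\Z^d$, with any sleep rate and a spread-out jump distribution of tail index $\alpha\le3$, when $d/\alpha$ is large. This covers walks of finite variance in high dimension and heavy-tailed walks in every dimension. We show that the steady state has an infinite-volume limit, in which an avalanche has size at least $s$ with probability of order $s^{-1/2}$.
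\end{abstract}

\section{Introduction}

The theory of self-organized criticality~\cite{BTW} makes two claims about a slowly driven dissipative system. It should reach a steady state that does not feel the shape of a large container, and in that state its avalanches should obey a power law. Activated Random Walks (ARW) are a leading candidate for a conservative stochastic system with this behavior~\cite{DMVZ,LS}.

Most of the rigorous theory concerns one number, the density. Rolla, Sidoravicius and Zindy~\cite{RSZ} proved that the threshold density is the same for all ergodic initial states. In dimension one it also equals the density of the steady state~\cite{HJJ,Forien}. Much less is known about the steady state itself and about its avalanches.

In this paper we prove both claims for a class of spread-out walks, and we determine the avalanche exponent. To our knowledge, this is the first avalanche exponent to be determined for an undirected stochastic sandpile on $\Z^d$.

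\paragraph{The steady state and its avalanches.}
Active particles jump at rate $1$. A particle that is alone falls asleep at rate $\lambda\in(0,\infty)$, and it wakes up when another one arrives. In the driven-dissipative system on a finite set $V\subset\Z^d$, particles that leave $V$ are removed, and a new particle is added whenever all are asleep. Let $\pi_V$ be the stationary law of the set of occupied sites, viewed as a measure on $\{0,1\}^{\Z^d}$.

Write $B_r(x)=x+[-r,r]^d\cap\Z^d$ and $B_r=B_r(0)$. Fix $\beta\in(0,1]$, $\alpha>0$, an integer $R_0\ge1$, and a finitely supported law $p_0$ on $\Z^d$ with mean zero. A jump from $x$ is drawn as follows.
\begin{itemize}
\item With probability $1-\beta$ the displacement has law $p_0$. We say that such a jump has \emph{range} $0$.
\item With probability $\beta$ an integer range $R$ is drawn, with $\PP(R\ge r)=(R_0/r)^\alpha$ for $r\ge R_0$, and the particle moves to a uniform site of $B_R(x)$.
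\end{itemize}
The jump distribution thus decays like $|x|^{-d-\alpha}$, and has finite variance when $\alpha>2$.

Given a configuration of sleeping particles on $\Z^d$, add one active particle at the origin. The \emph{size} $S\le\infty$ of the resulting avalanche is the total number of jumps. We write $\PP^\mu$ when the configuration has law $\mu$.

\begin{theorem}\label{thm:main}
Let $\alpha\in(0,3]$ and $d\ge\max\{1,10^{11}\alpha\}$, and let $\beta$ and $p_0$ be as above. If $R_0$ is large enough, the following holds for every $\lambda\in(0,\infty)$.
\begin{enumerate}[(a)]
\item There is a translation-invariant, mixing measure $\mu$ such that $\pi_V\to\mu$ weakly along every sequence of finite sets $V\uparrow\Z^d$.
\item There are $c,C>0$ such that, for all $s\ge1$,
\[
c\,s^{-1/2}\le\PP^\mu(S\ge s)\le C\,s^{-1/2}.
\]
\end{enumerate}
\end{theorem}

Part (a) is the statement of Conjecture~13 of Levine and Silvestri~\cite{LS}, for these walks. Part (b) says that avalanches are almost surely finite and have the mean-field exponent, usually written $\tau=3/2$. Taking $\alpha\in(2,3]$ gives diffusive walks in high dimension, and taking $\alpha$ small gives examples in every dimension. In both cases $p_0$ may be the simple random walk and $\beta$ may be arbitrarily small.

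The proof does use the polynomial tail, so the purely nearest-neighbor model remains open. The constant $10^{11}$ is not optimized, and for diffusive walks the predicted upper critical dimension is four~\cite{LH}. We do not discuss the relation between the density of $\mu$ and the threshold density.

\paragraph{Heuristics for the exponent.}
Suppose that a particle is removed whenever it makes a jump of range larger than $\ell$. In the steady state of this truncated system, one added particle causes on average exactly one removal, because mass is conserved. Now put the removed particles back. They land at random in large cubes, so each should start an almost independent copy of the same avalanche. The full avalanche then resembles a critical branching process, whose total size has tail $s^{-1/2}$.

The difficulty is that putting particles back changes the steady state, and does so in a way that is correlated with the instructions. No formula for that state is available, nor any correlation inequality to compare avalanches with branching processes. We show by induction on $\ell$ that the errors are summable over scales. Conservation restores the mean to exactly one at each step.

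\paragraph{Mathematical overview.}
For the deterministic Abelian sandpile, the infinite-volume limit~\cite{AJ} and the avalanche exponents in $d\ge5$~\cite{BHJ,Hut} come from a bijection with spanning trees. No such bijection is known for ARW. The results closest to ours are one-dimensional. Avalanches reach distance $r$ with probability at least $1/r$~\cite{HJJM}, a bound improved in~\cite{JJM} by a factor that tends to infinity. The one-site marginals of the point-source aggregate converge~\cite{HRS}. The particle number on the complete graph is analyzed in~\cite{JKM}.

We use the exact sampling theorem of Levine and Liang~\cite{LL} and the soft local times of Popov and Teixeira~\cite{PT}. The latter were brought to ARW in the multi-scale argument of Sidoravicius and Teixeira~\cite{ST}. A union bound over deterministic drivings, as a way to handle an adaptive driving, appears in~\cite{JJM}. Our diagrams are in the spirit of the tree-graph bounds of Aizenman and Newman~\cite{AN}. The use of a spread-out model follows Hara and Slade~\cite{HS}, and truncating the range scale by scale is familiar from long-range percolation.

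\section{Definitions and tools}\label{sec:tools}

In this section we fix conventions, recall the site-wise representation, and collect the basic properties of the truncated systems. We end with soft local times.

\paragraph{Conventions.}
Distances are in the supremum norm, and functions act on kernels from the left, so $(fG)(y)=\sum_xf(x)G(x,y)$. Let $a_R$ be the probability that a jump has range $R$, and let
\[
\eps_\ell=\sum_{R>\ell}a_R,\qquad \chi_\ell=1/\eps_\ell,\qquad N=\ell^d .
\]
We fix the numbers
\[
\theta=10^{-3},\qquad \gamma=10^6,\qquad m=10^3\gamma,\qquad M=10^8\gamma^2 .
\]
The scale $\ell$ is always large in terms of $d,\alpha,\beta,p_0$. In \S\ref{sec:tools} and \S\ref{sec:sparse}, constants do not depend on $V$, $\lambda$ or $R_0$. Since $\chi_L\le(L+1)^\alpha/\beta$, our assumptions give
\begin{equation}\label{eq:chi}
\chi_L\le CL^3,\qquad\text{and}\qquad \chi_L\le N^{\theta/10}\quad\text{for }L\le2\ell^\gamma .
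\end{equation}

A quantity is \emph{negligible} if it is at most $C_k\ell^{-k}$ for every $k$, and an event is negligible if its probability is. We freely take unions of polynomially many negligible events. A \emph{cell} is a box whose sides all have between $\ell$ and $2\ell$ sites. Every cube $B_R(x)$ with $R\ge\ell$ can be partitioned into cells.

\paragraph{Site-wise representation.}
Each site $x$ carries a list of i.i.d.\ jumps and a list of i.i.d.\ Bernoulli marks $F(x,n)$, $n\ge0$, with mean $q=\lambda/(1+\lambda)$. The mark $F(x,n)$ records whether a sleep instruction lies between jumps $n$ and $n+1$. A site that has made $n$ jumps is \emph{unstable} if it holds more than $F(x,n)$ particles. Toppling it executes its next jump.

We use the following standard facts~\cite{Rolla}. The outcome of stabilization does not depend on the order of topplings, or on when particles are added. The \emph{odometer}, which counts the jumps from each site, increases with the initial configuration. Forcing particles to jump from stable sites can only increase it. The number of \emph{arrivals} at $x$ counts the initial particles and the jumps into $x$. It is also monotone, and together with the marks it determines the odometer and the final state at $x$.

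\paragraph{Truncated systems.}
Call a jump \emph{long} if its range exceeds $\ell$. In the \emph{level-$\ell$ system on $V$}, a particle is removed when it makes a long jump or leaves $V$. Let $G$ be the Green function of a single walk removed in the same way. Its row and column sums are at most $\chi_\ell$. Let $\pi^\ell_V$ be the law of the final configuration when we start with one particle per site. Without truncation this law is $\pi_V$~\cite{LL}.

\begin{lemma}[Exact sampling]\label{lem:exact}
Let $\eta\ge1$ on $V$ be independent of the instructions. Then the final configuration has law $\pi_V^\ell$. One more particle at $x$ raises the expected number of arrivals at $y$, and of jumps from $y$, by exactly $G(x,y)$.
\end{lemma}

\begin{proof}
Move the extra particle first, until it is removed. These topplings are legal because it is never alone. The remaining instructions are again i.i.d.
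\end{proof}

Call $\eta$ \emph{standard} if it is a deterministic configuration, at least $1$ on $V$, plus independent Poisson variables.

\begin{lemma}[A priori bound]\label{lem:apriori}
If $\eta$ is standard with means at most $a$, then a given site has more than $4\chi_\ell(a+b)$ arrivals with probability at most $e^{-b}$.
\end{lemma}

\begin{proof}
Force every particle to walk until it is removed. A walk from $x$ visits $z$ with probability $G(x,z)/G(z,z)$, and then does so a geometric number of times with mean $G(z,z)\le\chi_\ell$. For $u=1/(4\chi_\ell)$, the moment generating function at $u$ of its number of visits is at most $1+2uG(x,z)$. That of the total is therefore at most $e^{a/2}$.
\end{proof}

\begin{lemma}[Localization]\label{lem:local}
Let $r\ge\ell^{8/5}$. For every $k$ and $x$,
\[
\sum_{|y-x|\ge r/3}\big(G(x,y)+G(y,x)\big)\le C_kr^{-k}.
\]
If $\eta$ is standard with means at most $2N$, then the systems on $V$ and on $V\cap B_r(z)$ have the same arrivals throughout $B_{r/2}(z)$, except with probability $C_kr^{-k}$.
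\end{lemma}

\begin{proof}
For $1\le R\le\ell$ we have $\chi_\ell a_R\le C\ell^3R^{-4}$. The steps of the truncated walk are thus centered, bounded by $\ell$, and of variance at most $C\ell^3/\chi_\ell$. It survives $\chi_\ell r^{1/16}$ steps with probability at most $e^{-r^{1/16}}$. By Bernstein's inequality, it travels distance $r/3$ within that time with probability at most $Ce^{-cr^{1/16}}$. This proves the first claim.

By Lemma~\ref{lem:apriori}, we may assume that no site of $B_r(z)$ has more than $r^{2d}$ arrivals. On $V\cap B_r(z)$, the system on $V$ then lies between two systems. One is the system on $V\cap B_r(z)$. The other is the same with $r^{2d}$ extra particles at each site within distance $\ell$ of the complement of $B_r(z)$. By Lemma~\ref{lem:exact} and the first claim, the expected difference of their arrivals on $B_{r/2}(z)$ is at most $C_kr^{-k}$.
\end{proof}

It follows that $\pi_V^\ell$ converges, as $V\uparrow\Z^d$, to a translation-invariant measure $\mu^\ell$. Let $Z_\ell$ be the number of long jumps in a level-$\ell$ avalanche started at the origin under $\mu^\ell$. Then
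\begin{equation}\label{eq:Z}
\E Z_\ell=1,\qquad \E Z_\ell^k\le C_kN^{2k},\qquad \PP(Z_\ell\ge2)\ge q(1-q)\eps_\ell^2 .
\end{equation}
Indeed, in finite volume the number of removed particles has mean one, by stationarity. It is at most one plus the number of visited sites. By Lemmas~\ref{lem:exact} and~\ref{lem:local}, the avalanche leaves $B_r$ with probability at most $C_kr^{-k}$ when $r\ge\ell^{8/5}$, uniformly in $V$. This gives the first two claims.

For the third, stabilize one particle per site, toppling the origin only when it holds two or more until all other sites are stable. The origin then has one particle and an unread mark, so it ends up occupied with probability at least $q$. If it is occupied and a particle is added, both leave by long jumps with probability $(1-q)\eps_\ell^2$.

\paragraph{Soft local times.}
Let $\Sigma$ be countable. The \emph{cloud} is a Poisson process on $\Sigma\times(0,\infty)$ of unit intensity over each element of $\Sigma$. A \emph{curve} is a function $\kappa:\Sigma\to[0,\infty)$, initially zero.

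\begin{lemma}[{\cite[\S4]{PT}}]\label{lem:slt}
Given a probability $g$ on $\Sigma$, replace $\kappa$ by $\kappa+\xi g$, where $\xi$ is the smallest value at which the curve meets a new point of the cloud. Then $\xi$ is exponential with mean one, the site of the new point has law $g$, and the two are independent. The points above the new curve form a Poisson process independent of the past. This step can be iterated, with $g$ depending on the past.
\end{lemma}

\section{Sparse avalanches}\label{sec:sparse}

In this section we prove that sparse avalanches in the truncated system are small and rarely meet, at every scale. After the statement and a sketch, we treat the first scales. The induction step then comes in five parts: concentration, coupling of two scales, sandwiching of the landings, freezing of a population, and counting of diagrams.

\begin{definition*}
Stabilize a configuration $\eta\ge1$ in the level-$\ell$ system on $V$. Then add more particles, called \emph{seeds}, and stabilize again. Among the sites that receive a particle in the second stage, join $x$ to $y$ if a second-stage jump that is not long goes from $x$ to $y$. The connected components are the \emph{clusters}.

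The \emph{weight} of a cluster is its number of seeds plus its number of second-stage jumps. A cluster is \emph{small} if it has weight at most $N^\theta$ and diameter at most $\ell^5$. Otherwise it is \emph{large}.
\end{definition*}

Clusters are useful because of the following consequence of monotonicity. If only some of the seeds are added, then each cluster makes a subset of its jumps, and this subset depends only on the seeds added to that cluster.

Let $H=N^{-1/20}$. We say that $\Hyp(\ell)$ holds if, for every finite $V$ and every $x$, with i.i.d.\ Poisson$(H)$ numbers of seeds,
\[
\PP(x\text{ is in a large cluster})\le N^{-M}.
\]
By Lemma~\ref{lem:exact}, this probability does not depend on $\eta$. The event is determined by the seeds, instructions and odometers in $B_{2\ell^5}(x)$. By Lemma~\ref{lem:local}, we may therefore assume $V\subseteq B_{\ell^6}(x)$, at a negligible cost.

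\begin{theorem}\label{thm:sparse}
There is $\ell_0$ such that, if $R_0>\ell_0^\gamma$, then $\Hyp(\ell)$ holds for all $\ell\ge\ell_0$.
\end{theorem}

Here is a sketch. We pass from $\ell$ to $L\approx\ell^\gamma$. The level-$L$ system is the level-$\ell$ system in which some removed particles are put back, each uniformly in a cube of radius larger than $\ell$. Under $\Hyp(\ell)$, the number of particles removed from a cell is concentrated. The particles put back are therefore sandwiched between two Poisson fields of almost equal intensity, except near a few bad spots.

We then freeze a slightly thicker layer of Poisson points, together with their clusters. New avalanches at level $L$ sample this population almost uniformly. They are thus dominated by a subcritical branching process of small clusters, and a count of diagrams gives $\Hyp(L)$.

\paragraph{The first scales.}
Let $\ell<R_0$. The truncated walk then has bounded steps and is removed with probability $\beta$ at each step. Put $r=\ell^{\theta/4}$. By Lemma~\ref{lem:exact}, seeds at distance more than $r$ from a site affect its arrivals with negligible probability. So, outside a negligible event, every site of a cluster is within distance $r$ of a seed. By Lemma~\ref{lem:apriori}, we may also assume that every site has at most $N^{\theta/4}$ arrivals.

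The probability that $x$ is within distance $r$ of a $3r$-connected set of $j$ seeds is at most $C_j(r^dH)^j$. This is below $N^{-2M}$ for a suitable fixed $j$. If there is no such set, the cluster of $x$ is covered by $j$ cubes of radius $r$, and it is small. Hence $\Hyp(\ell)$ holds for all large $\ell<R_0$.

It remains to prove that, for large $\ell$, $\Hyp(\ell)$ implies $\Hyp(L)$ whenever $\lfloor L^{1/\gamma}\rfloor=\ell$. We assume $\Hyp(\ell)$ for the rest of this section. Note that $\ell^\gamma\le L\le2\ell^\gamma$.

\paragraph{Concentration.}
A given site is seeded with probability at least $H/2$. So $\Hyp(\ell)$ implies that
\begin{equation}\label{eq:single}
\PP(\text{a single seed at }y\text{ produces a large cluster})\le2N^{1/20-M}.
\end{equation}
After stabilizing $\eta$, let $J(A)$ be the number of long jumps that were made from the set $A$. Let $Z_y$ be the number of further long jumps caused by a single seed at $y$.

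\begin{lemma}\label{lem:conc}
Let $V\subseteq B_{\ell^{8/5}}(z)$, and let $\eta$ be $1$ plus independent Poisson variables with means at most $2N^{\theta/2}$. For any $A$ and $j$, each of the following holds except with probability $N^{-M/300}$.
\begin{enumerate}[(i)]
\item $J(A)$ is within $N^{5/6}$ of its mean.
\item $\#\{y\in A\cap V:Z_y=j\}$ is within $N^{7/8}$ of its mean.
\end{enumerate}
\end{lemma}

\begin{proof}
Resample the instructions and the initial value at one site $x$. Outside a negligible event, $x$ makes at most $N^\theta$ jumps in either version. Away from $x$, both versions then lie between two systems on $V\setminus\{x\}$. The first starts from $\eta$. The second has, in addition, the particles sent by the first $N^\theta$ jumps of both lists at $x$.

These extra particles are independent of the instructions away from $x$. Add them one at a time, and apply Lemma~\ref{lem:exact} and~\eqref{eq:single} on $V\setminus\{x\}$. Except with probability $N^{1-M}$, we find that the two versions agree outside a set $U\ni x$ of at most $3N^{2\theta}$ sites. We also find that $J(A)$ changes by at most $3N^{2\theta}$.

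For (ii), note that $Z_y$ is unchanged unless the avalanche from $y$, in the first version, visits $U$. Suppose that more than $N^{1/20+2\theta}$ of these avalanches visit one site $v$. With conditional probability at least $1/2$, a Poisson$(H)$ set of seeds contains more than $N^\theta$ of their starting points, and then $v$ is in a large cluster. By $\Hyp(\ell)$, this situation occurs for some $v$ with probability at most $2|V|N^{-M}$. Otherwise the count in (ii) changes by at most $3N^{1/20+4\theta}$.

Let $k=M/5$. The exceptional events have total probability at most $N^{3-M}$, and both variables have $L^{2k}$ norm at most $CN^2$. The $L^k$ norms of the two changes are therefore at most $4N^{2\theta}$ and $4N^{1/20+4\theta}$. Reveal the sites one by one and apply Burkholder's inequality. Since $|V|\le CN^{8/5}$, the two centered variables have $L^k$ norms at most $CN^{4/5+2\theta}$ and $CN^{17/20+4\theta}$. Markov's inequality concludes the proof.
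\end{proof}

\paragraph{Coupling two scales.}
Let $V\subseteq B_{L^6}$ and $\Lambda=B_{2L^6}$. Define
\[
t=1-\frac{\eps_L}{\eps_\ell},\qquad \tau=\frac{1+t}2,\qquad
g(x,y)=\chi_\ell\sum_{\ell<R\le L}a_R\frac{\I_{\{y\in B_R(x)\}}}{|B_R|},\qquad g(x,\partial)=1-t .
\]
On $\Z^d$, the kernel $g$ is symmetric, has total mass $t$, and is at most $1/N$. Also $1-t\ge1/\chi_L$.

We build the level-$L$ system as follows. The instruction lists say which jumps are long, but not where these land. When a long jump is made from $x$, its landing site is drawn from $g(x,\cdot)$ by Lemma~\ref{lem:slt}, using an independent cloud on $\Z^d\cup\{\partial\}$. The particle is removed if it lands outside $V$.

In \emph{Phase 1} we stabilize one particle per site. In \emph{Phase 2} we add particles and stabilize again. There are two versions of Phase 2.
\begin{enumerate}[(A)]
\item Raise the curve by $L^{-d/20}$ on $V$, and add the points so covered. We call them \emph{sources}. They are the seeds in $\Hyp(L)$.
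\item Add one particle, at a uniform site of $B_\ell$ drawn from the cloud. This version is used in \S\ref{sec:proof}.
\end{enumerate}

For a function $w\ge0$, let $\Pi(w)$ be the configuration of cloud points over $V$ that lie on or below the graph of $w$. Let $J[w](x)$ be the number of long jumps from $x$ when $1+\Pi(w)$ is stabilized in the level-$\ell$ system. Let $\kappa_i$ be the curve at the end of Phase $i$. By the Abelian property, the state at that time is the level-$\ell$ stabilization of $1+\Pi(\kappa_i)$.

Outside a negligible event, we have on $\Lambda$
\begin{equation}\label{eq:curve}
|\kappa_i-J[\kappa_i]g|\le2N^{-1/6},\qquad \kappa_i\le N^{\theta/2}.
\end{equation}
Indeed, $J[\kappa_i]\le N^{\theta/4}$ by Lemma~\ref{lem:apriori} at level $L$. Apart from the initial rise in Phase 2, the difference at $y$ equals $\sum_j(\xi_j-1)g(x_j,y)$, summed over the long jumps. This is a martingale with $\sum_jg(x_j,y)^2\le N^{\theta/4-1}$, so Bernstein's inequality applies.

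\paragraph{Sandwiching the landings.}
For a function $w$, let $Tw=\eps_\ell(w\I_V)Gg$. The operator $T$ is positive and has norm at most $t$ in the supremum norm. For deterministic $w\ge0$, Lemma~\ref{lem:exact} gives $\E J[w]g=\E J[0]g+Tw$. There is thus a solution $w_*$ of $w_*=\E J[w_*]g$, and $0\le w_*\le\chi_L$.

Let $X\subseteq\Lambda$ have at most $m$ points. These will be the bad spots. Put
\[
X^+=X+B_{2\ell^6},\qquad \D=X+B_{\ell^{35}},\qquad
e=4N^{-1/6}+N^\theta\I_{X^+}g,\qquad f=2\sum_{n\ge0}\tau^{-n}T^ne .
\]
For $0\le n\le N$, let $w_n^\pm$ be $w_*\pm\tau^{-n}f$, truncated to the interval $[0,N^{\theta/2}]$. Write $w^\pm=w_0^\pm$. We also set
\[
h=N^{-1/10},\qquad\delta=N^{-1/7},\qquad\rho=N^{-1/40}.
\]

We claim that
\begin{equation}\label{eq:f}
f\le\delta\quad\text{outside }\D .
\end{equation}
The constant part of $e$ contributes at most $16\chi_LN^{-1/6}$. For the other part, take the level-$L$ jump kernel on $\Z^d$ and divide its weights $a_R$, $R>\ell$, by $\tau$. The result has total mass at most $1-\eps_L/2$. Let $G'$ be its Green function. The contribution to $f$ is at most $2N^\theta\chi_\ell\,\I_{X^+}G'$.

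Paths that use some range above $\ell^7$ contribute to $\I_{X^+}G'$ at most $(2\chi_L)^2|X^+|/|B_{\ell^7}|\le C\chi_L^2/N$. The steps of range at most $\ell^7$ have total mass at most $1-\eps_{\ell^7}/2\le1-c\ell^{-21}$. At least $\ell^{27}$ of them are needed to leave $\D$, so the other paths contribute a negligible amount. This proves~\eqref{eq:f}.

Let $\mathcal W$ be the deterministic family of the functions
\[
w_n^\pm,\qquad w^-+H\I_{\D^c},\qquad w^-+h\I_{\D^c},\qquad w^-+h\I_{A\setminus\D},
\]
over all $X$, all $n$ and all cells $A\subseteq\Lambda$. Since $|\Lambda|\le N^{7\gamma}$, it has at most $N^{7\gamma(m+2)}$ members. Let $r=\ell^{8/5}$. Call $z\in\Lambda$ \emph{bad} if one of the following happens for some $w\in\mathcal W$, in the level-$\ell$ system started from $1+\Pi(w)$.
\begin{itemize}
\item On $V\cap B_r(z)$, the variable $J(A)$ deviates from its mean by more than $N^{5/6}$, where $A$ is $B_{r/2}(z)$ or a cell containing $z$.
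\item On $V\cap B_{\ell^6}(z)$, with seeds $\Pi(w+H)-\Pi(w)$, the site $z$ is in a large cluster.
\end{itemize}
Let $E_X$ be the event that all bad sites lie in $X^+$.

By Lemma~\ref{lem:conc} and $\Hyp(\ell)$, a site is bad with probability at most $N^{-M/400}/|\Lambda|$. Sites at mutual distances greater than $2\ell^6$ are bad independently. Taking for $X$ a maximal set of bad sites that are separated in this way, we get
\begin{equation}\label{eq:EX}
\PP(E_\emptyset^c)\le N^{-M/400},\qquad \PP(\text{no }E_X\text{ occurs})\le N^{-Mm/400}\le L^{-2dM}.
\end{equation}
By Lemmas~\ref{lem:apriori} and~\ref{lem:local}, outside a negligible event the system on $V$ satisfies
\begin{equation}\label{eq:good}
|J[w](A)-\E J[w](A)|\le N^{5/6}+1
\end{equation}
for all $w\in\mathcal W$, whenever $z$ is not bad and $A$ is $B_{r/2}(z)$ or a cell containing $z$.

\begin{lemma}\label{lem:sandwich}
On $E_X$, outside a negligible event, $w^-\le\kappa_1\le\kappa_2\le w^+$ on $\Lambda$.
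\end{lemma}

\begin{proof}
Let $w\in\mathcal W$, and split the cubes in the definition of $g$ into cells. A cell that meets $V$ either satisfies~\eqref{eq:good} or lies in $X^+$. In the latter case we use $J[w],\E J[w]\le N^\theta$, from Lemma~\ref{lem:apriori}. Hence
\[
|(J[w]-\E J[w])g|\le2N^{-1/6}+N^\theta\I_{X^+}g .
\]
Suppose that $w_n^-\le\kappa_i\le w_n^+$ for some $n\ge1$. Then $J[w_n^-]\le J[\kappa_i]\le J[w_n^+]$. By~\eqref{eq:curve},
\[
|\kappa_i-w_*|\le\tau^{-n}Tf+e\le\tau^{-(n-1)}f ,
\]
where we used $Tf=\tau(f-2e)$ and $\tau\ge1/2$. So $w_{n-1}^-\le\kappa_i\le w_{n-1}^+$. The descent starts at $n=N$, where the two bounds are $0$ and $N^{\theta/2}$.
\end{proof}

\paragraph{Freezing a population.}
Fix $X$. The \emph{base state} is the level-$\ell$ stabilization of $1+\Pi(w^-)$. Take as seeds the cloud points over $V\setminus\D$ between $w^-$ and $w^-+H$, together with $N$ particles at each site of $V\cap\D$. From now on, ``cluster'' refers to these seeds. Small clusters do not meet $\D$.

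The \emph{population} consists of the cloud points over $\Lambda\setminus\D$ between $w^-$ and $w^-+h$. For a population point $s$ in a small cluster, let $\K(s)$ be the set of long jumps made by that cluster when all its population points are added. For other $s$, let $\K(s)=\emptyset$. Call $s$ \emph{crowded} if it lies in a small cluster together with another population point.

\begin{lemma}\label{lem:pop}
On $E_X$, outside a negligible event, the following hold for every cell $A\subseteq\Lambda$.
\begin{enumerate}[(i)]
\item The large clusters lie within distance $2\ell^{35}$ of $X$ and have total weight at most $N^{38}$. If $X=\emptyset$, there are none.
\item The number of population points in $A$ is within $\rho h|A|$ of $h|A\setminus\D|$. At most $\rho h|A|$ of them lie below $w^-+2\delta$.
\item At most $N^{-1/24}h|A|$ points in $A$ are crowded.
\item Both $\sum_{s\in A}|\K(s)|$ and $\sum_s\#\{\text{jumps in }\K(s)\text{ made from }A\}$ are at most $(1+\rho)h|A|$.
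\end{enumerate}
\end{lemma}

\begin{proof}
A site at distance more than $\ell^6$ from $\D$ is not bad, so by Lemma~\ref{lem:local} it is not in a large cluster. At most $CN^{35}$ sites remain, and each contributes at most $N^2$ to the weight, by Lemma~\ref{lem:apriori}. This proves (i). Item (ii) is a Poisson estimate.

For (iii) and (iv) we may assume $A\not\subseteq\D$, so that $A$ contains a site $z$ which is not bad. Call a small cluster \emph{incident} to $A$ if it has a seed in $A$ or makes a long jump from $A$. These jumps are among those counted by $J[w^-+H\I_{\D^c}](A)-J[w^-](A)$. By Lemma~\ref{lem:exact}, this difference has mean at most $H|A|$. By~\eqref{eq:good} and a Poisson estimate, there are at most $5H|A|$ incident clusters.

Given the base state, the instructions and the sites of the seeds, each seed outside $\D$ is a population point independently with probability $h/H$. Small clusters are thus crowded independently, each with probability at most $N^{2\theta}(h/H)^2$. By a Chernoff bound, at most $10N^{2\theta-1/20}h|A|$ incident clusters are crowded. Each contributes at most $N^{2\theta}$ to any of the counts in (iii) and (iv). Their total contribution is at most $N^{-1/24}h|A|$, which proves (iii).

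It remains to count the uncrowded points in (iv). Their contribution to the second sum is at most $J[w^-+h\I_{\D^c}](A)-J[w^-](A)$. Their contribution to the first sum is at most the total increase in long jumps from $w^-$ to $w^-+h\I_{A\setminus\D}$. By Lemmas~\ref{lem:exact} and~\ref{lem:local}, that increase takes place inside $B_{r/2}(z)$, outside a negligible event. Both increases have mean at most $h|A|$, and~\eqref{eq:good} completes the proof.
\end{proof}

Now condition on the instructions, on Phase 1, and on the sites of the seeds and of the population points. We do not reveal any heights above $\kappa_1$. Assume that those conclusions of Lemmas~\ref{lem:sandwich} and~\ref{lem:pop} which are determined by this information hold. The unused population points have independent heights, uniform between the curve and $w^-+h$, and this remains true as the curve rises. Over $\D\cup\{\partial\}$ the cloud is still Poisson.

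Halt Phase 2 as soon as one of the following happens:
\begin{itemize}
\item the curve exceeds $w^-+2\delta$ somewhere outside $\D$;
\item more than $N$ points have been used at a site of $\D$;
\item more than $\rho h|A|$ population points have been used in some cell $A$.
\end{itemize}
By~\eqref{eq:f} and the two lemmas, halting on $E_X$ has negligible probability. Until it halts, Phase 2 only makes jumps that belong to clusters.

Suppose that a long jump $a$ is made from $x$. As the curve rises, an unused population point $s$ is hit at a rate between $g(x,s)/h$ and $g(x,s)/(h-2\delta)$. An element $y$ of $\D\cup\{\partial\}$ is hit at rate $g(x,y)$. By Lemma~\ref{lem:pop}(ii), the total rate is at least $1-2\rho$. Call the population points and the sites of $\D$ \emph{targets}. Given the past, $a$ lands on the target $s$ before halting with probability at most
\[
k(a,s)=(1+4\rho)\,g(x,s)/h .
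\]
In version (A), each population point is a source independently, with probability at most $2L^{-d/20}/h\le N^{1-\gamma/20}$. Hence, for $j$ distinct population points and distinct jumps $a_i$,
\begin{equation}\label{eq:product}
\PP(\text{the }j\text{ points are sources, and each }a_i\text{ is made and lands on }s_i)\le N^{j(1-\gamma/20)}\prod_ik(a_i,s_i).
\end{equation}
By Lemma~\ref{lem:pop} and~\eqref{eq:chi}, we have $t+6\rho\le\tau$ and therefore
\begin{equation}\label{eq:sums}
\sum_sk(a,s)\le2,\qquad\sum_sk(a,s)|\K(s)|\le\tau,\qquad\sum_s\sum_{a\in\K(s)}k(a,s')\le\tau .
\end{equation}
Here $s$ runs over the population and $s'$ is any target.

\paragraph{Counting diagrams.}
Form a directed graph on the clusters. It has an edge for each long jump of Phase 2 that lands in $V$, leading to the cluster where the jump lands. In version (A), merge the large clusters and the cluster of the origin, if there is one, into a single vertex $o$. Every vertex has weight at most $\omega=N^{39}$. The level-$L$ cluster of the origin is contained in the undirected component of $o$.

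For each vertex other than $o$, keep only the edge that first brought it a particle in Phase 2, unless that particle was a source. This gives a forest, whose trees are rooted at $o$ or at vertices containing a source.

A \emph{path} is a sequence $(a_1,s_1),\dots,(a_n,s_n)$ with $a_{i+1}\in\K(s_i)$. Give it the value $\prod_ik(a_i,s_i)$. By~\eqref{eq:sums}, the paths from a given vertex to small clusters have total value at most $2\omega/(1-\tau)\le\omega N^\theta$. The same holds for the paths from small clusters to a given vertex.

A \emph{diagram} at a vertex $v$ is an undirected tree containing $v$, made of directed paths, in which all vertices other than $v$ are small clusters. Some of its junctions or leaves may carry a marked source. Attach the paths one at a time, starting from $v$, and use~\eqref{eq:product}. The expected number of diagrams present in the graph, with $n$ paths and $j$ marked sources, is at most
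\begin{equation}\label{eq:diagram}
C_n\,(\omega N^\theta)^n\,N^{j(2-\gamma/20)} .
\end{equation}
We draw three conclusions, each valid outside a negligible event.

First, any $j$ descendants of a vertex in the forest span a diagram with at most $2j$ paths. The number of descendants thus has $j$-th moment at most $C_j(\omega N^\theta)^{2j}$, for every $j$. Hence
\begin{equation}\label{eq:tree}
\text{every tree has at most }(\omega N^\theta)^3\text{ vertices.}
\end{equation}

Second, by~\eqref{eq:sums}, the paths with $n$ edges that end in small clusters have total value at most $2\omega|\Lambda|\tau^{n-1}$. So no tree has depth more than $\chi_L\log^2L$. By~\eqref{eq:chi},
\begin{equation}\label{eq:depth}
\text{every tree lies within distance }L^{9/2}\text{ of its root.}
\end{equation}

Third, suppose that the component of $o$ contains at least $j$ other trees. We can join $j$ of them successively to the tree of $o$, using $j$ edges outside the forest. Add the forest paths from the roots to the endpoints of these edges. The result is a diagram at $o$ with $j$ marked sources, at most $2j$ endpoints and at most $2j$ further branch points. It therefore has at most $5j$ paths. By~\eqref{eq:diagram}, this has probability at most $C_jN^{j(202-\gamma/20)}\le C_jN^{-j}$.

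If the component has at most $j$ trees, then by~\eqref{eq:tree} it has weight at most $jN^{120}$, which is less than $L^{d\theta}$ for large $\ell$. By~\eqref{eq:depth}, it is covered by $j+m+1$ cubes of radius $2L^{9/2}$. The level-$L$ cluster of the origin is connected by steps of length at most $L$, so its diameter is at most $L^5$.

Since $j$ is arbitrary, it is negligibly likely that $E_X$ occurs and the origin is in a large level-$L$ cluster. There are polynomially many sets $X$. With~\eqref{eq:EX}, this gives $\Hyp(L)$, and Theorem~\ref{thm:sparse} follows. \qed

\section{The steady state and its avalanches}\label{sec:proof}

We now prove Theorem~\ref{thm:main}. Fix $R_0>\ell_0^\gamma$, so that all of \S\ref{sec:sparse} is available at every large scale. We keep its notation, with $\ell=\lfloor L^{1/\gamma}\rfloor$ and $X=\emptyset$. Constants may now depend on $\lambda$ and $R_0$.

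\paragraph{The infinite-volume limit.}
Write $\|\cdot\|_A$ for the total variation distance between the marginals on $A$. Let $V\subseteq B_{L^6}$. By Lemma~\ref{lem:sandwich}, on $E_\emptyset$ the arrivals in Phase 1 lie between those for $1+\Pi(w^-)$ and those for $1+\Pi(w^+)$. By Lemma~\ref{lem:exact} and~\eqref{eq:f}, these two differ at a given site with probability at most $2\delta\chi_\ell$. The final state for $1+\Pi(w^-)$ has law $\pi^\ell_V$.

Using~\eqref{eq:EX}, and Lemma~\ref{lem:local} to remove the restriction on $V$, we obtain
\[
\|\pi_V^L-\pi_V^\ell\|_A\le|A|N^{-1/8}\qquad\text{for all finite }V\text{ and }A\subseteq B_{L^5}.
\]
For fixed $V$ we have $\pi_V^L\to\pi_V$ as $L\to\infty$, since a jump of range larger than $L$ lands in $V$ with vanishing probability. Summing over the scales $\ell,\ell^\gamma,\ell^{\gamma^2},\dots$ gives
\begin{equation}\label{eq:cauchy}
\|\pi_V-\pi_V^\ell\|_A\le C|A|N^{-1/8}\qquad\text{for all finite }V\text{ and }A\subseteq B_{\ell^6}.
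\end{equation}

Since $\pi_V^\ell\to\mu^\ell$ for each $\ell$, the measures $\pi_V$ converge along every exhaustion to $\mu=\lim_\ell\mu^\ell$. This limit is translation-invariant, and~\eqref{eq:cauchy} holds for $\mu$ and $\mu^\ell$.

To see that $\mu$ is mixing, consider two fixed local events, one of them translated by a large vector $x$, and take $\ell=\lceil|x|^{1/2}\rceil$. By Lemma~\ref{lem:local}, they are independent under $\mu^\ell$ up to a negligible error. By~\eqref{eq:cauchy}, their correlation under $\mu$ tends to zero. This proves part (a).

\paragraph{The branching approximation.}
Consider the following branching process, started from one individual. Each individual makes a number of jumps distributed as $Z_\ell$. Each jump creates a new individual with probability $t$, and is discarded otherwise. Let $\tilde Z$ be the total number of discarded jumps. Then $\E\tilde Z=1$.

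\begin{lemma}\label{lem:branch}
The following hold for large $\ell$.
\begin{enumerate}[(i)]
\item The laws of $Z_L$ and $\tilde Z$ are within $N^{-1/40}$ in total variation, and $\PP(Z_L>N^{8\theta})\le N^{-M/500}$.
\item A level-$\ell$ avalanche from the origin under $\mu^L$ can be coupled with $Z_\ell$ so that, except with probability $N^{-1/40}$, it stays in $B_{\ell^5}$ and makes exactly $Z_\ell$ long jumps.
\end{enumerate}
\end{lemma}

\begin{proof}
Use version (B) with $V=B_{L^6}$. By Lemma~\ref{lem:local} and translation invariance, the number of jumps sent to $\partial$ in Phase 2 has the law of $Z_L$, up to a negligible error.

On $E_\emptyset$ there are no large clusters, and the forest is a single tree, rooted at the cluster where the added particle lands. Its vertices have weight at most $N^\theta$, so~\eqref{eq:tree} and~\eqref{eq:depth} apply with $\omega=N^\theta$. Except with probability $2N^{-M/400}$, Phase 2 thus has at most $N^{8\theta}$ jumps and landings, all within $B_{L^5}$. This gives the tail bound in (i).

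Let $Y_1,Y_2,\dots$ be the successive landing sites, where $Y_1$ is that of the added particle. Let $Z_y$ refer to the base state. By Lemma~\ref{lem:pop}(iii) and the bound $k(a,s)$, each landing hits a crowded point with conditional probability at most $2N^{-1/24}$. If none does, the landings lie in distinct clusters, which are still in their base state when they are hit. Then the $i$-th landing causes exactly $Z_{Y_i}$ long jumps.

Apply Lemma~\ref{lem:conc}(ii) and Lemma~\ref{lem:local} to each cell $A\subseteq B_{2L^5}$ and each $j\le N^\theta$. Except with probability $N^{-M/400}$, the proportion of $y\in A$ with $Z_y=j$ is always within $2N^{-1/8}$ of $\PP(Z_\ell=j)$. By~\eqref{eq:single}, the empirical law of $Z_y$ over each such cell is then within $N^{-1/9}$ of the law of $Z_\ell$.

Now condition only on the instructions, Phase 1 and the earlier landings. On the event $\kappa_1\ge w^-$, this determines all the $Z_y$. By Lemma~\ref{lem:slt}, the next long jump is sent to $\partial$ with probability $1-t$. Otherwise its landing site is a mixture of uniform laws on cells, as is $Y_1$. We can therefore couple the $Z_{Y_i}$, one at a time, with independent copies of $Z_\ell$.

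Up to the smaller errors above, the coupling fails with probability at most $N^{8\theta}(2N^{-1/24}+N^{-1/9})$, which is much less than $N^{-1/40}$. This proves (i). The first step of the coupling proves (ii).
\end{proof}

\paragraph{An almost invariant function.}
For $x\in(0,1]$, define
\[
\varphi_\ell(x)=1-\E(1-x)^{Z_\ell},\qquad
\Psi_\ell(x)=\eps_\ell\,\frac{x-\varphi_\ell(x)}{\varphi_\ell(x)^2}.
\]
Define $\tilde\varphi$ and $\tilde\Psi$ in the same way from $\tilde Z$, with $\eps_L$ in place of $\eps_\ell$. The branching property gives $\tilde\varphi(x)=\varphi_\ell(x')$, where $x'=(1-t)x+t\tilde\varphi(x)\in(0,1]$. Since $x'-\tilde\varphi(x)=(1-t)(x-\tilde\varphi(x))$ and $\eps_L=(1-t)\eps_\ell$, we get
\begin{equation}\label{eq:invariant}
\tilde\Psi(x)=\Psi_\ell(x').
\end{equation}

Next we compare $\Psi_L$ with $\tilde\Psi$. Let $u_x(z)=zx-1+(1-x)^z$. Then $0\le u_x(z)\le z^2x^2$, and $u_x(z)\ge x^2$ for $z\ge2$. Both $Z_L$ and $\tilde Z$ have mean exactly one, so
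\[
x-\varphi_L(x)=\E u_x(Z_L),\qquad x-\tilde\varphi(x)=\E u_x(\tilde Z).
\]

By~\eqref{eq:Z}, Lemma~\ref{lem:branch} and the Cauchy--Schwarz inequality, $\E[Z_L^2;Z_L>N^{8\theta}]\le N^{-1}$. By~\eqref{eq:Z} and~\eqref{eq:single}, $\E Z_\ell^j\le2N^{j\theta}$ for $j\le4$. The genealogy of four discarded jumps has at most seven segments, each contributing a factor at most $1/(1-t)\le\chi_L$. Its branch points have total out-degree at most six. Hence $\E\tilde Z^4\le CN^{6\theta}\chi_L^7\le N^{7\theta}$, and so $\E[\tilde Z^2;\tilde Z>N^{8\theta}]\le N^{-9\theta}$. Using the total variation bound for the values up to $N^{8\theta}$, we conclude that
\[
|\varphi_L(x)-\tilde\varphi(x)|\le\big(N^{16\theta-1/40}+N^{-9\theta}+N^{-1}\big)x^2\le N^{-\theta}x^2 .
\]

By~\eqref{eq:Z}, $\PP(\tilde Z\ge2)\ge(1-t)^2\,\PP(Z_\ell\ge2)\ge c\eps_L^2$. It follows that $x-\tilde\varphi(x)\ge c\eps_L^2x^2$ and, by concavity, that $\tilde\varphi(x)\ge c\eps_L^2x$. With~\eqref{eq:chi} and~\eqref{eq:invariant}, this gives
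\[
\Psi_L(x)=\big(1+O(N^{-\theta/2})\big)\,\Psi_\ell(x'),\qquad\text{uniformly in }x\in(0,1].
\]

For each fixed $\ell$, by~\eqref{eq:Z}, the function $\Psi_\ell$ lies between two positive constants. Starting from any large $L$, iterate the last display until the scale falls in a fixed finite range. The errors are summable, so $c\le\Psi_L(1)\le C$ for all large $L$. Since $\varphi_\ell(1)=\PP(Z_\ell>0)$, this means that
\begin{equation}\label{eq:survive}
c\sqrt{\eps_\ell}\le\PP(Z_\ell>0)\le C\sqrt{\eps_\ell}\qquad\text{for all large }\ell .
\end{equation}

\paragraph{The avalanche exponent.}
Let $Q_\ell$ be the $\PP^\mu$-probability that the untruncated avalanche contains a jump of range larger than $\ell$. It does so if and only if the level-$\ell$ avalanche, run with the same instructions, makes a long jump.

Take $L=\ell^\gamma$. By~\eqref{eq:cauchy} at scale $L$, the measures $\mu$ and $\mu^L$ are within $CN^{6-\gamma/8}$ of each other on $B_{\ell^6}$. By Lemma~\ref{lem:branch}(ii), it follows that $|Q_\ell-\PP(Z_\ell>0)|\le2N^{-1/40}$. By~\eqref{eq:chi} and~\eqref{eq:survive},
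\[
c\sqrt{\eps_\ell}\le Q_\ell\le C\sqrt{\eps_\ell}\qquad\text{for all large }\ell .
\]

Run the avalanche one jump at a time. Let $I$ be the index of its first long jump, with $I=\infty$ if there is none. The event $\{S\ge n,\ I\ge n\}$ is decided before the $n$-th jump is read, so
\[
Q_\ell=\eps_\ell\sum_{n\ge1}\PP^\mu(S\ge n,\ I\ge n).
\]
The terms are non-increasing in $n$. For $n=\lceil\chi_\ell\rceil$ we therefore have $\PP^\mu(S\ge n,\,I\ge n)\le Q_\ell$, and also $\PP^\mu(I<n)\le Q_\ell$. Hence $\PP^\mu(S\ge n)\le2Q_\ell\le Cn^{-1/2}$. Since $\eps_{\ell+1}/\eps_\ell\to1$, this proves the upper bound in part (b) for all $s$.

Finally, the upper bound gives, for every integer $s\ge1$,
\[
c\sqrt{\eps_\ell}\le Q_\ell\le\PP^\mu(S\ge s)+\eps_\ell\sum_{n<s}\PP^\mu(S\ge n)\le\PP^\mu(S\ge s)+C\eps_\ell\sqrt s .
\]
Choose $\ell$ so that $s\,\eps_\ell\in[c_1/2,c_1]$, where $c_1$ is a small constant. The last term is then at most half of the left-hand side. This proves the lower bound and completes the proof of Theorem~\ref{thm:main}. \qed

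\end{document}
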